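\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dive}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}^{N-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bn}{\bm{n}}
\numberwithin{equation}{section}

\begin{document}

\title{On the graph property and the regularity of variational solutions to the Bernoulli problem with gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
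\maketitle

\begin{abstract}
This paper deals with variational solutions of the one-phase Bernoulli problem with gravity over a flat bed, which in the plane describes steady water waves. Solutions are required to lie below the stagnation level and to satisfy Bernstein's inequality. Nothing is assumed about minimality, symmetry, periodicity, or the topology and regularity of the free boundary. It is proved that, in every dimension, the free boundary is a graph over the bed, has a Lipschitz constant that depends only on the dimension, and is analytic away from stagnation points.
\end{abstract}

\section{Introduction}
The variational theory of the one-phase Bernoulli problem goes back to Alt and Caffarelli \cite{AC}, who studied the minimizers of
\begin{equation}
\label{JAC}
J(u) \coloneqq \int \left(|\nabla u|^2 + \chi_{\{u > 0\}}Q^2\right)d\bx
\end{equation}
in a domain of $\RR^N$. For $Q$ smooth and positive, the free boundary of a minimizer is smooth outside a small closed set, which is empty if $N = 2$ and can be nonempty if $N \ge 7$ (see \cite{DSJ}). General critical points behave much worse. Singular cones exist already for $N = 3$ (see \cite{AC}), and in any dimension two sheets of the free boundary may collapse onto each other. We refer to Kriventsov and Weiss \cite{KW1} for rectifiability and compactness results in this class.

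Critical points are the relevant objects in the theory of water waves. Write $\bx = (x,y) \in \RR^{N-1} \times [0,\infty)$, let $m, h > 0$, and take $Q^2 = (h - y)_+$. This leads to the problem
\begin{equation}
\label{WW}
\left\{
\begin{array}{rll}
\Delta u = & 0 & \text{ in } \{u > 0\}, \\
|\nabla u|^2 = & (h - y)_+ & \text{ on } \partial\{u > 0\}, \\
u = & m & \text{ on } \{y = 0\}.
\end{array}
\right.
\end{equation}
For $N = 2$, $u$ is the stream function of a steady irrotational gravity wave and $\{u = 0\}$ is the air. For $N \ge 3$, (\ref{WW}) is the mathematical generalization studied by Varvaruca and Weiss in \cite{VW}; it does not describe three-dimensional Euler flows.

Periodic minimizers for (\ref{WW}) are flat, as shown by Arama and Leoni in \cite{AL}. In \cite{GL1}, Gravina and Leoni obtained non-flat minimizers by forcing $u$ to vanish on a vertical slit. In \cite{GL2} they proved that a symmetric free boundary can reach the tip of the slit only horizontally, and asked whether regular water waves can be produced in this way. More recently, Kriventsov and Weiss \cite{KW2} constructed non-flat critical points by a mountain pass argument.

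All these works allow the air to have several components, and whether it really can has remained an open question. The proof of the Stokes conjecture in \cite{VW} assumes that the number of components is locally finite, and the regularity theorem in \cite{KW2} leaves open the possibility of a cusp at which other parts of the free boundary accumulate. If $N = 2$ and the free boundary is known in advance to be a single curve, then it is a graph, by results of Spielvogel \cite{Sp}, Toland \cite{To02}, and Varvaruca \cite{Va07}, \cite{Va08}. Their proofs use a conformal parametrization of the fluid, which is not available for general topology or for $N \ge 3$.

In this paper we answer the question in every dimension, for the following class of solutions.

\begin{definition}
\label{defsol}
A Lipschitz function $u \colon \RR^{N-1} \times [0,\infty) \to [0,\infty)$ is a \emph{variational solution} of $(\ref{WW})$ if
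\begin{itemize}
\item[$(i)$] $u = m$ on $\{y = 0\}$, $u = 0$ in $\{y \ge h\}$, and $u$ is harmonic in $\{u > 0\} \cap \{y > 0\}$;
\item[$(ii)$] for every $\bm{\phi} \in C^1_c(\{0 < y < h\};\RR^N)$,
\[
\int \left(|\nabla u|^2\dive\bm{\phi} - 2\nabla u \cdot D\bm{\phi}\,\nabla u + \chi_{\{u > 0\}}\dive\big((h - y)\bm{\phi}\big)\right)d\bx = 0;
\]
\item[$(iii)$] $|\nabla u|^2 \le (h - y)_+$ almost everywhere.
\end{itemize}
\end{definition}

Condition $(ii)$ says that $u$ is critical for domain variations. Condition $(iii)$ is Bernstein's inequality: the pressure in the fluid is at least atmospheric. It is also a hypothesis of Theorems A and B in \cite{VW}, and for periodic solutions it follows from the free boundary condition in the viscosity sense (see Proposition \ref{bernstein}). The main result of the paper is the following.

\begin{thm}
\label{main}
Given $N \ge 2$ and $m, h > 0$, let $u$ be a variational solution of $(\ref{WW})$. Then there exists $f \colon \RR^{N-1} \to (0,h]$ such that
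\[
\{u > 0\} = \{(x,y) : 0 \le y < f(x)\}.
\]
Furthermore, the following hold:
\begin{itemize}
\item[$(i)$] $u/(h - y)$ is strictly decreasing with respect to $y$ in $\{u > 0\}$;
\item[$(ii)$] $f$ is analytic in $\{f < h\}$, and there the free boundary condition holds in the classical sense;
\item[$(iii)$] $|\nabla u| \le -40N\,\partial_y u$ in $\{u > 0\}$, and $f$ is Lipschitz continuous with constant at most $40N$.
\end{itemize}
\end{thm}

Thus there are no air bubbles and no overhangs. None of the singularities of (\ref{JAC}) occurs below the stagnation level $\{y = h\}$, not even those that minimizers exhibit for $N \ge 7$. The statement is global, and its proof uses the bed. It also holds for periodic waves on deep water (see Remark \ref{deep}). The constant in $(iii)$ is not optimal; for symmetric monotone waves in the plane, a much better one is due to Amick \cite{Am}.

The proof is based on the method of moving planes of Alexandrov and Serrin \cite{Se}, and has to overcome two difficulties. The first is that gravity has the wrong sign for reflections of $u$, because $Q$ increases with the depth $t \coloneqq h - y$. We reflect instead $w \coloneqq u/t$, which satisfies
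\[
\Delta w + \frac{2}{t}\partial_t w = 0 \quad \text{in } \{u > 0\}, \qquad |\nabla w| = t^{-1/2} \quad \text{on } \partial\{u > 0\}.
\]
The boundary condition now has the right sign, and so does the first order term, provided the planes start from the bed. Substitutions of this kind are familiar from the theory of vortex rings and vortex pairs (see \cite{Bu}, \cite{Ni}).

The second difficulty is that the planes must cross a free boundary of unknown regularity. The idea that smoothness can be a conclusion of the method is due to Choi, Haslhofer, Hershkovits, and White (see \cite{HHW}); their version for varifolds requires tangent cones of multiplicity one. Here we run the method for $w - \e t^3$. The resulting inequality remains strict under blow-up, and we show that only half-space solutions satisfy it (see Theorem \ref{class}).

We give three applications. The first concerns the set $\Sigma \coloneqq \{f = h\}$ of stagnation points.

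\begin{cor}
\label{stokes}
Under the assumptions of Theorem \ref{main}, $\Sigma$ has Hausdorff dimension at most $N - 2$. If $N = 2$, then $\Sigma$ is discrete and, for every $x_0 \in \Sigma$,
\[
f(x) = h - \frac{|x - x_0|}{\sqrt{3}} + o(|x - x_0|) \quad \text{as } x \to x_0.
\]
\end{cor}

The corner of $120^\circ$ was established in \cite{AFT} and \cite{Pl} for symmetric monotone waves, and in \cite{VW} for finitely many air components. The dimension bound was proved in \cite{VW} for the non-degenerate stagnation points. See \cite{DPY} and \cite{DYZ} for recent local results. Corollary \ref{stokes} follows by combining Theorem \ref{main} with the blow-up method of \cite{VW}.

Next, the estimates of Theorem \ref{main} yield waves of greatest height in every dimension.

\begin{thm}
\label{existence}
Given $N \ge 2$ and $h, \la > 0$, let $k \coloneqq 2\pi/\la$ and let $\tau_0$ be the unique solution in $(0,h/3)$ of
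\[
2\tau k\coth(k(h - \tau)) = 1.
\]
For every $H \in (h - \tau_0, h]$ there exist $m > 0$ and a variational solution of $(\ref{WW})$ with $\max f = H$. The function $f$ is nonconstant, even and $\la$-periodic in each variable, and invariant under permutations of the variables.
\end{thm}

For $N = 2$ such results are classical (see \cite{AT}, \cite{To78}, and, for approaches without Nekrasov's equation, \cite{CS}, \cite{KL}). For $N \ge 3$ and $H = h$ we know of no earlier examples other than trivial extensions of plane waves.

Finally, we return to the question raised in \cite{GL2}. For periodic functions, let $\J_h$ be the functional (\ref{JAC}) with $Q^2 = (h - y)_+$, integrated over one period.

\begin{thm}
\label{nomin}
Let $u$ be a variational solution of $(\ref{WW})$ which is $\la$-periodic in each horizontal variable. Assume that $\J_h(u) \le \J_h(v)$ for every periodic Lipschitz function $v$ such that $0 \le v \le u$, $v = m$ on $\{y = 0\}$, and $\|\nabla(u - v)\|_{L^2} + \|\chi_{\{u > 0\}} - \chi_{\{v > 0\}}\|_{L^1}$ is sufficiently small. Then $u$ depends only on $y$.
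\end{thm}

These competitors respect the constraint on the slit. Hence, for no choice of the parameters is a non-flat water wave a local minimizer in the sense of \cite{GL2}. For smooth plane waves, the underlying instability is well known (see, for example, \cite{BDT}).

\subsection{Plan of the paper}
Section \ref{background} collects the results that we use from the literature. In Section \ref{blowups} we introduce a compact class of solutions and study their blow-up limits, and in Section \ref{classification} we classify those that satisfy a strict reflection inequality. Section \ref{proofmain} contains the proof of Theorem \ref{main}. Corollary \ref{stokes} and Theorem \ref{nomin} are proved in Section \ref{consequences}, and Theorem \ref{existence} in Section \ref{proofexistence}.

\section{Background results}
\label{background}
From now on we use the depth $t = h - y$ as vertical coordinate and write $\bx = (x,t)$. The bed is $\{t = h\}$, the stagnation level is $\{t = 0\}$, and $\bm{e} \coloneqq \nabla t$.

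Let $q$ be a positive affine function. A continuous function $u \ge 0$ is a \emph{viscosity solution} with weight $q$ if it is harmonic in $\{u > 0\}$ and has the following property: whenever $\varphi$ is of class $C^2$, $\nabla\varphi \ne 0$, and $\varphi_+$ touches $u$ from below (resp.\ from above) at a point of $\partial\{u > 0\}$, then $|\nabla\varphi|^2 \le q$ (resp.\ $|\nabla\varphi|^2 \ge q$) at that point. The next theorem combines Theorems 1.1 and 1.2 of De Silva \cite{DS}, which extend work of Caffarelli, with the higher regularity theory of \cite{KN}.

\begin{thm}
\label{flat}
Let $u$ be a viscosity solution with weight $q$ in $B_1$, with $\bm{0} \in \partial\{u > 0\}$ and $q(\bm{0}) = 1$.
\begin{itemize}
\item[$(i)$] There exists $\delta_0 = \delta_0(N) > 0$ such that if $|\nabla q| \le \delta_0$ and $(\bn \cdot \bx - \delta_0)_+ \le u \le (\bn \cdot \bx + \delta_0)_+$ for a unit vector $\bn$, then in $B_{1/2}$ the free boundary is an analytic graph in the direction $\bn$, $u$ is analytic up to it, and $|\nabla u|^2 = q$ on it. The derivatives of each order of $u$ and of the graph are bounded by universal constants.
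\item[$(ii)$] If the free boundary is a Lipschitz graph, then the same regularity holds near $\bm{0}$.
\end{itemize}
\end{thm}

We also need a weighted isoperimetric inequality, which follows by approximation from the case $p = 1$ of the Sobolev inequality in \cite{CR}. If $E \subset \{t > 0\}$ is bounded and has locally finite perimeter in $\{t > 0\}$, then
\begin{equation}
\label{iso}
\left(\int_E \sqrt{t}\,d\bx\right)^{1 - \frac{1}{N + 1/2}} \le C(N)\int_{\{t > 0\}}\sqrt{t}\,d|D\chi_E|.
\end{equation}

The following version of the theorems of Crandall and Rabinowitz is Theorem 4.3 in \cite{SW}, applied in the open set where the derivative is Fredholm of index zero.

\begin{thm}
\label{bif}
Let $X, Y$ be Banach spaces, $I$ an open interval, and $\mathcal{O} \subset I \times X$ an open set containing $I \times \{0\}$. Let $\mathcal{F} \in C^2(\mathcal{O};Y)$ vanish on $I \times \{0\}$, and let $D_\xi\mathcal{F}$ be Fredholm of index zero at every zero $(\tau,\xi)$ of $\mathcal{F}$. Assume that the kernel of $D_\xi\mathcal{F}(\tau_0,0)$ is spanned by $\xi_0 \ne 0$, and that its range does not contain $\partial_\tau D_\xi\mathcal{F}(\tau_0,0)\xi_0$. Then, near $(\tau_0,0)$, the closure in $\mathcal{O}$ of $\{\mathcal{F} = 0,\ \xi \ne 0\}$ is a curve $(\tau(s), s\xi_0 + o(s))$. The component of this closure through $(\tau_0,0)$ either is not compact or contains a point $(\tau,0)$ with $\tau \ne \tau_0$.
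\end{thm}

We conclude with a criterion for condition $(iii)$ in Definition \ref{defsol}. For classical solutions it goes back to \cite{Sp}, and the blow-up argument is standard.

\begin{prop}
\label{bernstein}
Let $u \ge 0$ be Lipschitz continuous, periodic in $x$, and satisfy condition $(i)$ in Definition \ref{defsol}. Assume that $|\nabla\varphi|^2 \le t_+$ at every zero of $u$ at which a smooth function $\varphi$ touches $u$ from below. Then $|\nabla u|^2 \le t_+$.
\end{prop}

\begin{proof}
By the maximum principle, every component of $\{u > 0\}$ reaches the bed. The function $|\nabla u|^2 - t$ is subharmonic in $\{u > 0\}$ and its $t$-derivative equals $-1$ on the bed. Hence its supremum $M$ is approached along points $\bx_n$ that converge to a zero $(x_0,t_0)$ of $u$.

Assume that $M > 0$ and let $\beta \coloneqq \sqrt{M + t_0}$. Rescale $u$ about a zero closest to $\bx_n$, by the distance between the two points. A subsequence converges to a function $u_0 \ge 0$ with $u_0(\bm{0}) = 0$, which is harmonic in a ball $B_1(\bn)$, $|\bn| = 1$, and satisfies $|\nabla u_0| \le |\nabla u_0(\bn)| = \beta$ there. Thus $u_0 = \beta\,\bn \cdot \bz$ in $B_1(\bn)$. For $0 < \beta' < \beta$, the function $\varphi \coloneqq \beta'\,\bn \cdot \bz + \beta(2N(\bn \cdot \bz)^2 - |\bz|^2)$ is strictly subharmonic and $u_0 - \varphi$ has a strict local minimum at $\bm{0}$. The nearby local minima for the rescaled functions must occur at zeros. Therefore $(\beta')^2 \le t_0$, which is false for $\beta'$ close to $\beta$.
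\end{proof}

\section{Blow-up limits}
\label{blowups}
In order to pass to limits we decouple $u$ from its characteristic function, as in \cite{KW1} and \cite{VW}.

\begin{definition}
Let $D \subset \RR^N$ be open and connected, $N \ge 1$, and let $q$ be affine and positive in $D$. A \emph{$q$-pair} in $D$ consists of a locally Lipschitz function $u \ge 0$ and a measurable function $\chi \colon D \to \{0,1\}$ such that $u$ is harmonic in $\{u > 0\}$, $\chi = 1$ in $\{u > 0\}$, $|\nabla u|^2 \le q$ almost everywhere, and
\begin{equation}
\label{inner}
\int_D \left(|\nabla u|^2\dive\bm{\phi} - 2\nabla u \cdot D\bm{\phi}\,\nabla u + \chi\dive(q\bm{\phi})\right)d\bx = 0 \quad \text{for all } \bm{\phi} \in C^1_c(D;\RR^N).
\end{equation}
We denote by $K$ the support in $D$ of the measure $\chi\,d\bx$, and set $F \coloneqq K \cap \{u = 0\}$.
\end{definition}

The distribution $\Delta u$ is a nonnegative measure supported in $\{u = 0\}$. In particular,
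\begin{equation}
\label{ibp}
\int_D \zeta|\nabla u|^2\,d\bx = -\int_D u\nabla u \cdot \nabla\zeta\,d\bx \quad \text{for all } \zeta \in C^1_c(D).
\end{equation}

\subsection{Density estimates and compactness}
\begin{lem}
\label{density}
Let $(u,\chi)$ be a $q$-pair in $D$. Then the following hold, with $c = c(N) > 0$:
\begin{itemize}
\item[$(i)$] $\sqrt{q}\,|D\chi| \le 2\Delta u$ as measures; in particular, $\chi$ is constant if $u \equiv 0$;
\item[$(ii)$] if $\bx \in K$, $B_r(\bx) \subset D$, and $\sup q \le 2\inf q$ in $B_r(\bx)$, then $\int_{B_r(\bx)}\chi \ge cr^N$;
\item[$(iii)$] if $q = t$, $\bx \in \overline{K}$, $B_r(\bx) \cap \{t > 0\} \subset D$, and $u$ vanishes on $\{t = 0\}$, then
\[
\int_{B_r(\bx) \cap \{t > 0\}}\sqrt{t}\,\chi \ge cr^{N + 1/2}.
\]
\end{itemize}
\end{lem}

\begin{proof}
If $u_\delta$ is a mollification of $u$, then $\Delta u_\delta \ge 0$ and
\[
\int_D \left(|\nabla u_\delta|^2\dive\bm{\phi} - 2\nabla u_\delta \cdot D\bm{\phi}\,\nabla u_\delta\right)d\bx = 2\int_D \Delta u_\delta\,\nabla u_\delta \cdot \bm{\phi}\,d\bx.
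\]
Letting $\delta \to 0^+$ and using (\ref{inner}), we get $|\int \chi\dive(q\bm{\phi})| \le 2\int\sqrt{q}\,|\bm{\phi}|\,d\Delta u$. This is $(i)$.

Since $|\nabla u| \le \sqrt{q}\,\chi$, for almost every $s < r$ we have
\begin{equation}
\label{flux}
\Delta u(B_s(\bx)) \le \int_{\partial B_s(\bx)}\sqrt{q}\,\chi\,d\HH.
\end{equation}
Let $V(s) \coloneqq \int_{B_s(\bx)}\chi$, which is positive for $s > 0$. By $(i)$ and (\ref{flux}), the perimeter of $\{\chi = 1\} \cap B_s(\bx)$ is at most $4V'(s)$. The isoperimetric inequality gives $V^{1 - 1/N} \le CV'$, and $(ii)$ follows by integration.

For $(iii)$, extend $u$ and $\chi$ by zero to $\{t \le 0\}$. Then $u$ is still subharmonic and (\ref{flux}) remains valid. If now $V(s) \coloneqq \int_{B_s(\bx)}\sqrt{t_+}\,\chi$, the weighted perimeter of $\{\chi = 1\} \cap B_s(\bx)$ is at most $3V'(s)$, and we conclude in the same way from (\ref{iso}).
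\end{proof}

\begin{lem}
\label{compact}
Let $(u_n,\chi_n)$ be $q_n$-pairs in $D$, where $q_n \to q > 0$ and $\{u_n\}_n$ is locally bounded. Then there is a $q$-pair $(u,\chi)$ such that, along a subsequence, $u_n \to u$ locally uniformly and in $H^1_{\loc}$, and $\chi_n \to \chi$ in $L^1_{\loc}$. Moreover, $K_n \to K$ locally in $D$ in the Hausdorff sense.
\end{lem}

\begin{proof}
The functions $u_n$ are locally equi-Lipschitz, and the $\chi_n$ are locally bounded in $BV$ by Lemma \ref{density} $(i)$. The limit $u$ is harmonic where positive, so (\ref{ibp}) holds for both $u_n$ and $u$, and this gives strong convergence in $H^1_{\loc}$. Hence (\ref{inner}) passes to the limit. Points of $K$ are limits of points of $K_n$ because $\chi_n \to \chi$, and the converse follows from Lemma \ref{density} $(ii)$.
\end{proof}

Convergence of pairs will always be understood in this sense.

\subsection{Homogeneity of blow-up limits}
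For $\bx_0 \in F$ let
\[
\Phi(r) \coloneqq r^{-N}\int_{B_r(\bx_0)}\left(|\nabla u|^2 + q\chi\right)d\bx - r^{-N-1}\int_{\partial B_r(\bx_0)}u^2\,d\HH.
\]
The monotonicity formula of Weiss (see Theorem 3.5 in \cite{VW}, whose proof uses only (\ref{inner}) and (\ref{ibp})) states that
\begin{equation}
\label{weiss}
\Phi'(r) = 2r^{-N}\int_{\partial B_r(\bx_0)}\left(\partial_r u - \frac{u}{r}\right)^2d\HH + r^{-N-1}\int_{B_r(\bx_0)}\chi\,(\bx - \bx_0) \cdot \nabla q\,d\bx.
\end{equation}
The last term is bounded by $|B_1||\nabla q|$. A \emph{blow-up limit} at $\bx_0$ is a limit $(u_0,\chi_0)$ of the pairs
\[
\left(\frac{u(\bx_0 + r_n\bz)}{r_n\sqrt{q(\bx_0)}},\ \chi(\bx_0 + r_n\bz)\right), \qquad r_n \to 0^+.
\]
It is a $1$-pair in $\RR^N$ whose support $K_0$ contains the origin. By (\ref{weiss}), $u_0$ is homogeneous of degree one and $\Phi(0^+) = q(\bx_0)\int_{B_1}\chi_0$.

Since (\ref{inner}) determines $D\chi_0$ from $u_0$, the difference $\chi_0(s\,\cdot) - \chi_0$ is constant for each $s > 0$. This constant is an integer and depends continuously on $s$, so it is zero. In the same way, if $u_0$ is invariant in a direction, then so is $\chi_0$.

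We call \emph{cone} a $1$-pair in $\RR^N$ with $\bm{0} \in K$ in which $u$ and $\chi$ are homogeneous of degrees one and zero. The cones $((\bn \cdot \bz)_+,\chi_{\{\bn \cdot \bz > 0\}})$, $|\bn| = 1$, are the \emph{half-space solutions}.

\begin{lem}
\label{plane}
Let $(u,\chi)$ be a cone such that $u = 0$ on a hyperplane $\{\bn \cdot \bz = 0\}$, $|\bn| = 1$. Then either it is a half-space solution, or $u = \alpha|\bn \cdot \bz|$ for some $\alpha \ge 0$ and $\chi \equiv 1$.
\end{lem}

\begin{proof}
If $N \ge 2$, then $\Delta_{\mathbb{S}^{N-1}}u + (N - 1)u$ is a nonnegative measure on each of the two open hemispheres. Testing it with the first Dirichlet eigenfunction $|\bn \cdot \bz|$ shows that it vanishes. Hence $u = \alpha_+(\bn \cdot \bz)_+ + \alpha_-(\bn \cdot \bz)_-$, as is obvious if $N = 1$. By Lemma \ref{density} $(i)$, $\chi$ takes constant values $\chi_\pm$ on the two sides, and they are not both zero. Equation (\ref{inner}) reduces to $\chi_+ - \alpha_+^2 = \chi_- - \alpha_-^2$. Since $\alpha_\pm = 0$ when $\chi_\pm = 0$, the result follows.
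\end{proof}

\subsection{Comparison and regular points}
\begin{lem}
\label{touch}
Let $(u,\chi)$ be a $q$-pair and $\bx_0 \in F$. Let $\varphi$ be of class $C^2$, with $\varphi(\bx_0) = 0$ and $u \le \varphi$ on $K$ near $\bx_0$. If $|\nabla\varphi(\bx_0)|^2 < q(\bx_0)$, then $\Delta\varphi(\bx_0) \ge 0$. If in addition $\varphi$ is harmonic, then $\varphi \equiv 0$ near $\bx_0$.
\end{lem}

\begin{proof}
Let $\bm{p} \coloneqq \nabla\varphi(\bx_0)/\sqrt{q(\bx_0)}$. A blow-up limit satisfies $0 \le u_0 \le \bm{p} \cdot \bz$ on $K_0$. If $\bm{p} \ne \bm{0}$, then $K_0$ lies in a half-space, and by Lemma \ref{plane} the limit is a half-space solution. This is impossible since $|\bm{p}| < 1$. Thus $\bm{p} = \bm{0}$, $u_0 \equiv 0$, and $K_0 = \RR^N$.

Since $\varphi \ge 0$ on $K$, and the rescalings of $K$ converge to $\RR^N$, we get $D^2\varphi(\bx_0) \ge 0$. Likewise, if $\varphi$ were harmonic and not identically zero, the first nonzero term of its Taylor series would be nonnegative. But a homogeneous harmonic polynomial of positive degree changes sign.
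\end{proof}

Wherever $K = \overline{\{u > 0\}}$, the function $u$ is a viscosity solution. Indeed, the condition for test functions from above is contained in the proof just given, and the one for test functions from below follows from $|\nabla u|^2 \le q$.

We say that $\bx_0 \in F$ is \emph{regular} if some blow-up limit at $\bx_0$ is a half-space solution.

\begin{lem}
\label{regular}
Near a regular point, $F$ is an analytic hypersurface, $\{u > 0\}$ is the region on one side of it, $K = \overline{\{u > 0\}}$, and $u$ is analytic up to $F$, with $|\nabla u|^2 = q$ on $F$. If $(u_n,\chi_n) \to (u,\chi)$, then for $n$ large the same is true for $(u_n,\chi_n)$ in a fixed neighborhood of the point, and both $F_n$ and $u_n|_{K_n}$ converge smoothly there.
\end{lem}

\begin{proof}
After a rescaling, it is enough to prove regularity with uniform bounds for every pair that is close enough in $B_4$ to a half-space solution, with $q$ close to $1$. For such a pair, each $\bx \in F \cap B_2$ is close to the hyperplane, so the quantity $\Phi(1)$ centered at $\bx$ is close to $|B_1|/2$. By (\ref{weiss}), $\Phi(0^+) < q(\bx)|B_1|$. Hence for blow-up limits at $\bx$ the function $\chi_0$ is not constant, and so $u_0 \not\equiv 0$. This shows that $K = \overline{\{u > 0\}}$ in $B_2$, where $u$ is therefore a viscosity solution. The flatness hypothesis of Theorem \ref{flat} $(i)$ follows from the uniform closeness of the functions and the Hausdorff closeness of the supports.
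\end{proof}

At a regular point we denote by $\nu \coloneqq \nabla u/|\nabla u|$ the inner normal and by $\nu_t$ its last component. Notice that $\partial_\nu\nabla u = \nabla|\nabla u|$ on $F$. If $q = t$, the function $t - |\nabla u|^2$ is nonnegative and vanishes on $F$, so its gradient there is $a\nu$ for some $a \ge 0$. Consequently,
\begin{equation}
\label{robin}
\partial_\nu\nabla u = \nabla|\nabla u| = \frac{\bm{e} - a\nu}{2\sqrt{t}} \quad \text{on } F.
\end{equation}

\section{A classification of cones}
\label{classification}
\begin{thm}
\label{class}
Let $N \ge 1$ and let $(u,\chi)$ be a cone. Assume that for some $\e > 0$
\begin{equation}
\label{refl}
u(x,s) - u(x,t) \ge \e(s - t) \quad \text{whenever } (x,t) \in K \text{ and } s \ge |t|.
\end{equation}
Then $(u,\chi)$ is a half-space solution.
\end{thm}

\begin{proof}
The choice $x = 0$, $t = -1$, $s = 1$ in (\ref{refl}) rules out the second alternative in Lemma \ref{plane}. This settles the case $N = 1$, and we proceed by induction. Let $N \ge 2$, let $\e$ be the largest constant for which (\ref{refl}) holds, and suppose that the cone is not a half-space solution. Then $u$ does not vanish on any hyperplane through the origin. We will use the following two facts.
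\begin{itemize}
\item[$(a)$] The function $u$ is not affine on any open subset of $\{u > 0\}$. Otherwise it would be linear on a component, and this component would be a half-space. In particular, $|\nabla u| < 1$ in $\{u > 0\}$, by the strong maximum principle for $|\nabla u|^2$.
\item[$(b)$] The function $u$ is not positive on all of $\{t \ge 0\} \setminus \{\bm{0}\}$. Otherwise Green's formula for $u$ and $t$ on the hemisphere would show that the integral of $u$ over the equator is zero.
\end{itemize}
\textbf{Step 1:} We claim that every point $\bz$ of $F^+ \coloneqq F \cap \{t \ge 0\} \setminus \{\bm{0}\}$ is regular.

If $\bz \in \{t = 0\}$, a blow-up limit at $\bz$ inherits (\ref{refl}) by Lemma \ref{compact}. By the homogeneity of $u$ it is invariant in the horizontal direction $\bz$. It is thus a cone in dimension $N - 1$, and the induction hypothesis applies.

In $\{t > 0\}$, (\ref{refl}) shows that $K = \overline{\{u > 0\}}$ and that $\partial_t u \ge \e$ where $u > 0$. Since $|\nabla u| \le 1$, $u$ is nondecreasing there in every direction $(\xi,1)$ with $|\xi| \le \e$. Hence the free boundary is locally a Lipschitz graph, and Theorem \ref{flat} $(ii)$ applies.

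\noindent\textbf{Step 2:} We show that $\partial_t u > \e$ on $F^+$ and in $\{u > 0\} \cap \{t > 0\}$.

At $\bz \in F^+$ we have $\nu_t = \partial_t u \ge \e$ by (\ref{refl}). By $(a)$ and Hopf's lemma, $\nabla|\nabla u|$ is a negative multiple of $\nu$, and so $\partial_\nu\partial_t u(\bz) < 0$. For small $\delta > 0$ the point $\bz + \delta\nu$ lies in $\{u > 0\} \cap \{t > 0\}$, where $\partial_t u \ge \e$. Therefore $\partial_t u(\bz) > \e$.

If $\partial_t u = \e$ at a point of $\{u > 0\} \cap \{t > 0\}$, then equality holds on a whole component of this set. Its boundary does not meet $F^+$, so the component is $\{t > 0\}$ and $F^+$ is empty. This contradicts $(b)$.

\noindent\textbf{Step 3:} For $t \le 0$ let $\varphi(x,t) \coloneqq u(x,-t) + 2\e t$. By (\ref{refl}), $u \le \varphi$ on $K \cap \{t < 0\}$, and $u$ is positive on the reflection of this set. In particular, $\varphi$ is harmonic near $K \cap \{t < 0\}$. We claim that
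\begin{equation}
\label{strictcone}
u < \varphi \quad \text{on } K \cap \{t < 0\}.
\end{equation}
Suppose first that equality holds at $\bx \in F \cap \{t < 0\}$, and let $\by$ be the reflection of $\bx$. Since $\partial_t u(\by) \ge \e$,
\[
|\nabla\varphi(\bx)|^2 = |\nabla_x u(\by)|^2 + (2\e - \partial_t u(\by))^2 \le |\nabla u(\by)|^2 < 1.
\]
By Lemma \ref{touch}, $\varphi \equiv 0$ near $\bx$. Then $u = 2\e t$ near $\by$, contrary to $(a)$.

If equality holds at a point where $u > 0$, then $u = \varphi$ on a component of $\{u > 0\} \cap \{t < 0\}$. By the previous case its boundary does not meet $\{t < 0\}$, so the component is the entire half-space. Thus $K = \RR^N$ and there are no regular points. By Step 1, $F^+$ is empty, again contrary to $(b)$. This proves (\ref{strictcone}).

At a point of $\{u > 0\} \cap \{t = 0\}$, Hopf's lemma for $\varphi - u$ now gives $2\e - 2\partial_t u < 0$. Together with Step 2, this yields
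\begin{equation}
\label{strictder}
\partial_t u > \e \quad \text{on } K \cap \{t \ge 0\} \setminus \{\bm{0}\}.
\end{equation}
\textbf{Step 4:} By the maximality of $\e$, there are $(x_n,t_n) \in K$ and $s_n \ge |t_n|$, $s_n > t_n$, such that
\[
\frac{u(x_n,s_n) - u(x_n,t_n)}{s_n - t_n} \to \e.
\]
By homogeneity we may assume that $|(x_n,s_n)| = 1$ and that $(x_n,t_n,s_n) \to (x,t,s)$. If $t < s$, equality holds in (\ref{refl}). This is excluded by (\ref{strictder}) when $t \ge 0$, and by (\ref{strictcone}) together with (\ref{refl}) at $(x,-t)$ when $t < 0$.

If $t = s$, then $(x,t)$ belongs either to $\{u > 0\} \cap \{t \ge 0\}$ or to $F^+$, where $\nu_t > 0$. In both cases, for $n$ large the segment joining $(x_n,t_n)$ to $(x_n,s_n)$ lies in $K$. Hence $\partial_t u(x,t) = \e$, which contradicts (\ref{strictder}).
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{proofmain}
Let $\U$ be the family of all $t$-pairs in $\{0 < t < h\}$ such that $u = 0$ on $\{t = 0\}$ and $u = m$ on $\{t = h\}$. It contains $(u,\chi_{\{u > 0\}})$ for every variational solution $u$, it is invariant under horizontal translations, and it is compact by Lemma \ref{compact}. We argue for all its members at once, which makes periodicity unnecessary.

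For a pair in $\U$ we have
\begin{equation}
\label{growth}
m - \sqrt{h}\,(h - t) \le u \le \tfrac{2}{3}t^{3/2}.
\end{equation}
In particular $m^2 < h^3$, and $u$ is harmonic in a fixed layer along the bed. By odd reflection, its derivatives are uniformly bounded near the bed.

\subsection{The reflection inequality}
Set
\[
\delta \coloneqq \frac{m^3}{3h^5}, \qquad \e \coloneqq \frac{\delta}{6h^2}, \qquad w \coloneqq \frac{u}{t}, \qquad v \coloneqq w - \e t^3.
\]
Notice that $3\e h^{5/2} < 1/2$. By (\ref{growth}), $w$ and $v$ tend to zero as $t \to 0^+$, uniformly in $x$ and over $\U$, and we extend them accordingly. A direct computation gives
\begin{equation}
\label{eqv}
\Delta v + \frac{2}{t}\partial_t v = -12\e t \quad \text{in } \{u > 0\}.
\end{equation}

\begin{prop}
\label{moving}
For every pair in $\U$, all points of $F$ are regular and $v(x,t) \le v(x,s)$ whenever $(x,t) \in K$ and $t \le s \le h$.
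\end{prop}

\begin{proof}
We call $\ell \in (0,h)$ \emph{admissible} if, for every pair in $\U$,
\begin{equation}
\label{adm}
v(x,t) \le v(x,s) \quad \text{whenever } (x,t) \in K, \quad t \le s \le h, \quad t + s \ge 2\ell.
\end{equation}
\textbf{Step 1:} We first show that
\begin{equation}
\label{bed}
w(x,h) - w(x,t) \ge \delta(h - t), \quad \text{and hence} \quad v(x,h) - v(x,t) \ge \frac{\delta}{2}(h - t),
\end{equation}
for all $x$ and all $t \in [0,h]$. Let $\tau \coloneqq m^2/h^2 < h$. If $t \le \tau$, then $w \le 2m/(3h)$ by (\ref{growth}), and the estimate follows from $m/(3h) \ge \delta h$. In $\{\tau < t < h\}$ the function $mt/h - u$ is bounded and superharmonic. It vanishes for $t = h$ and is at least $m\tau/(3h)$ for $t = \tau$. It is therefore at least $m\tau(h - t)/(3h^2)$, and it remains to divide by $t \le h$.

By (\ref{bed}), $\partial_t v \ge \delta/2$ on the bed. Thus $\partial_t v > 0$ in a layer that does not depend on the pair, and every $\ell$ close to $h$ is admissible.

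\noindent\textbf{Step 2:} In this step and in the next two, $\ell$ is admissible. Then $\partial_t v \ge 0$ in $\{u > 0\} \cap \{t \ge \ell\}$. Let $\bz = (z,\tau) \in F$ with $\tau \ge \ell$. The inequality in (\ref{adm}) reads
\[
\frac{u(x,s)}{s} - \frac{u(x,t)}{t} \ge \e(s^3 - t^3).
\]
Rescaling it about $\bz$ and using the convergence of the supports, we see that every blow-up limit at $\bz$ satisfies (\ref{refl}) with the constant $3\e\tau^{5/2}$. By Theorem \ref{class}, $\bz$ is regular and $\nu_t(\bz) > 0$.

\noindent\textbf{Step 3:} Let $\bx = (x,t) \in \overline{K}$ with $0 \le t < \ell$ and $s \coloneqq 2\ell - t \le h$, and let $\by \coloneqq (x,s)$. We claim that
\begin{equation}
\label{strict}
v(\bx) < v(\by).
\end{equation}
By (\ref{bed}) we may assume that $s < h$. Define
\[
g(x',t') \coloneqq v(x',2\ell - t') + \e(t')^3, \qquad \varphi(x',t') \coloneqq t'g(x',t').
\]
By (\ref{adm}), $u \le \varphi$ on $K$ near $\bx$, and $w(\by) \ge \e(s^3 - t^3) > 0$. Hence $g$ and $\varphi$ are smooth near $\bx$. If $t > 0$, then (\ref{eqv}) and $\partial_t v(\by) \ge 0$ give
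\begin{equation}
\label{super}
\Delta\varphi(\bx) = -2\left(1 + \frac{t}{s}\right)\partial_t v(\by) - 12\e t(s - t) < 0.
\end{equation}
Suppose that $v(\bx) = v(\by)$.

\noindent\emph{Case 1:} Assume that $u(\bx) > 0$. Then $\varphi - u$ has a local minimum at $\bx$, contrary to (\ref{super}).

\noindent\emph{Case 2:} Assume that $u(\bx) = 0$ and $t > 0$. Then $g(\bx) = 0$, and so
\[
\nabla\varphi(\bx) = t\big(\nabla_x w(\by),\ 3\e t^2 - \partial_t v(\by)\big).
\]
Since $|3\e t^2 - \partial_t v(\by)| \le 3\e s^2 + \partial_t v(\by) = \partial_t w(\by) \le \partial_t u(\by)/s$, we obtain
\[
|\nabla\varphi(\bx)|^2 \le \frac{t^2}{s^2}|\nabla u(\by)|^2 \le \frac{t^2}{s} < t.
\]
In view of (\ref{super}), this contradicts Lemma \ref{touch}.

\noindent\emph{Case 3:} Assume that $t = 0$. Then $g(\bx) = 0$, and so $u \le Cr^2$ in $B_r(\bx)$. Along a sequence $r \to 0^+$, the $t$-pairs $(r^{-3/2}u(\bx + r\,\cdot),\chi(\bx + r\,\cdot))$ converge in $\{t > 0\}$ to a pair $(0,\chi_0)$. By Lemma \ref{density} $(i)$ and $(iii)$, $\chi_0 \equiv 1$. As $g \ge 0$ on $K$, the linear part of $g$ at $\bx$ is nonnegative on the half-space. Since $\partial_t g(\bx) = -\partial_t v(\by) \le 0$, it must vanish. The quadratic part is then nonnegative on the half-space, and hence everywhere. On the other hand, (\ref{eqv}) gives $\Delta g(\bx) = \Delta v(\by) = -12\e s < 0$. This proves (\ref{strict}).

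\noindent\textbf{Step 4:} We claim that
\begin{equation}
\label{mirror}
\partial_t v > 0 \quad \text{on } K \cap \{t = \ell\}.
\end{equation}
Let $\bz$ be a point of this set. If $u(\bz) > 0$, then near $\bz$ the function $\varphi - u$ is nonnegative and strictly superharmonic in $\{t < \ell\}$, and it vanishes on $\{t = \ell\}$. By Hopf's lemma, $-2\ell\,\partial_t v(\bz) = \partial_t(\varphi - u)(\bz) < 0$.

If $u(\bz) = 0$, then $\bz$ is regular by Step 2. The function
\[
W \coloneqq t^2\partial_t v = t\partial_t u - u - 3\e t^4
\]
is nonnegative at $\bz + r\nu$ for small $r \ge 0$, because $\nu_t > 0$. Suppose that $W(\bz) = 0$. Then $\partial_\nu W(\bz) \ge 0$ and $\nu_t = 3\e\ell^{5/2} < 1/2$. However, by (\ref{robin}),
\[
\partial_\nu W(\bz) = \sqrt{\ell}\left(\nu_t^2 + \frac{1 - a\nu_t}{2} - 1\right) - 12\e\ell^3\nu_t < 0.
\]
This proves (\ref{mirror}).

\noindent\textbf{Step 5:} Let $\ell$ be the infimum of the admissible values, and suppose that $\ell > 0$. By continuity and (\ref{bed}), $\ell$ is admissible. Since smaller values are not, after horizontal translations we find pairs $(u_n,\chi_n) \in \U$, points $(0,t_n) \in K_n$, and $s_n \in (t_n,h]$ such that
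\[
v_n(0,t_n) > v_n(0,s_n), \qquad t_n + s_n \to 2\ell.
\]
We may assume that $(u_n,\chi_n) \to (u,\chi) \in \U$, $t_n \to t$, and $s_n \to s$. Then $(0,t) \in \overline{K}$; when $t = 0$ this follows from Lemma \ref{density} $(iii)$. Moreover, $v(0,t) \ge v(0,s)$, so (\ref{strict}) forces $t = s = \ell$.

Either $u(0,\ell) > 0$, or $(0,\ell)$ is a regular point with $\nu_t > 0$. By Lemma \ref{regular} and (\ref{mirror}), for $n$ large the segment joining $(0,t_n)$ to $(0,s_n)$ lies in $K_n$ and $\partial_t v_n > 0$ on it. This is a contradiction. Thus every $\ell \in (0,h)$ is admissible, and the regularity of $F$ follows from Step 2.
\end{proof}

Let $\eta(x) \coloneqq \inf\{t : (x,t) \in K\}$ and $f \coloneqq h - \eta$. By Proposition \ref{moving}, $\{u > 0\} = \{t > \eta\}$ and
\begin{equation}
\label{mono}
\partial_t u - w = t\partial_t w \ge 3\e t^3 \quad \text{in } K.
\end{equation}
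The set $F$ is the graph of $\eta$ over $\{\eta > 0\}$, and it is analytic with $\nu_t > 0$. This proves parts $(i)$ and $(ii)$ of Theorem \ref{main}. It also shows that $\chi = \chi_{\{u > 0\}}$ almost everywhere, so every member of $\U$ is a variational solution.

\subsection{The slope estimate}
Inequality (\ref{mono}) does not control the slope near $\{t = 0\}$. We improve it by a maximum principle argument in the spirit of Li and Yau \cite{LY}.

\begin{proof}[Proof of Theorem \ref{main} $(iii)$]
Let $A \coloneqq 10\sqrt{N}$ and $L \coloneqq 40N$. For $\sigma > 0$ define, on $K$ and on the bed,
\[
Z \coloneqq \partial_t u - \frac{w}{2}, \qquad \bm{V} \coloneqq (\nabla u, Aw), \qquad \Gamma \coloneqq |\bm{V}|, \qquad \rho(t) \coloneqq L\left(1 + \frac{\sigma^3}{t^3}\right), \qquad P_\sigma \coloneqq \rho Z - \Gamma.
\]
\textbf{Step 1:} By (\ref{mono}) and (\ref{growth}), $Z \ge w/2 + 3\e t^3$ and $0 < \Gamma \le (1 + A)\sqrt{t}$. Hence
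\begin{equation}
\label{Plower}
P_\sigma \ge 3\e L\sigma^3 - (1 + A)\sqrt{t}.
\end{equation}
For $\sigma$ large, $P_\sigma \ge 0$ for all pairs in $\U$. Suppose that the infimum of the values with this property is positive, and from now on let $\sigma$ denote it. For $\sigma_n \nearrow \sigma$ there are pairs and points at which $P_{\sigma_n} < 0$, and by (\ref{Plower}) these points stay away from $\{t = 0\}$. By compactness, Proposition \ref{moving}, and Lemma \ref{regular}, there is a pair in $\U$ for which $P_\sigma \ge 0$ vanishes at a point $\bx$ with $0 < t \le h$. We show that this is impossible.

\noindent\textbf{Step 2:} On the bed, $\nabla_x u = 0$ and $w \le \partial_t u$, so $P_\sigma \ge (L/2 - 1 - A)\partial_t u > 0$. On $F$, (\ref{robin}) gives
\[
Z = \sqrt{t}\,\nu_t, \qquad \Gamma = \sqrt{t}, \qquad \partial_\nu Z = -\frac{a\nu_t}{2\sqrt{t}}, \qquad \partial_\nu\Gamma = \frac{\nu_t - a}{2\sqrt{t}}.
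\]
If $\bx \in F$, then $\rho\nu_t = 1$ at $\bx$, and
\[
\partial_\nu P_\sigma(\bx) = \rho'\nu_t Z - \frac{\nu_t}{2\sqrt{t}} < 0.
\]
This cannot happen at a minimum point. Thus $\bx$ is an interior point of the fluid, and $\Delta P_\sigma(\bx) \ge 0$.

\noindent\textbf{Step 3:} All quantities in this step are evaluated at $\bx$. Since $\Gamma = \rho Z$, we have $Z \le \Gamma/L$ and $w \le 2\Gamma/L$. Consequently,
\begin{equation}
\label{sizes}
A^2w^2 \le \frac{\Gamma^2}{4N}, \qquad 2A^2wZ \le \frac{\Gamma^2}{8}, \qquad |\nabla u|^2 \ge \frac{7}{8}\Gamma^2, \qquad t|\nabla w| = |\nabla u - w\bm{e}| \ge \frac{9}{10}\Gamma.
\end{equation}
Moreover, $t^2\Delta w = -2(\partial_t u - w) \ge -2Z$, and therefore $t^2\Delta Z \le Z$. Setting $\bm{b} \coloneqq \nabla\Gamma/\Gamma$, we have
\[
\Gamma\Delta\Gamma = |D\bm{V} - \bm{V} \otimes \bm{b}|^2 + \bm{V} \cdot \Delta\bm{V} = |D^2u - \nabla u \otimes \bm{b}|^2 + A^2|\nabla w - w\bm{b}|^2 + A^2w\Delta w.
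\]
The matrix $D^2u$ is symmetric and has zero trace. Keeping only the antisymmetric part and the trace of $D^2u - \nabla u \otimes \bm{b}$, we find
\[
|D^2u - \nabla u \otimes \bm{b}|^2 \ge \frac{|\nabla u|^2|\bm{b}|^2 - (\nabla u \cdot \bm{b})^2}{2} + \frac{(\nabla u \cdot \bm{b})^2}{N} \ge \frac{|\nabla u|^2|\bm{b}|^2}{N}.
\]
Also, $|\nabla w - w\bm{b}|^2 \ge \frac{1}{2}|\nabla w|^2 - w^2|\bm{b}|^2$. By (\ref{sizes}), it follows that
\[
\frac{t^2\Delta\Gamma}{\Gamma} \ge \frac{t^2|\bm{b}|^2}{2N} + 40N - \frac{1}{8}.
\]
On the other hand, $\nabla P_\sigma = 0$ gives $\rho\,\partial_t Z = \partial_t\Gamma - \rho'Z$. Since $t|\rho'| \le 3\rho$ and $t^2\rho'' \le 12\rho$,
\[
\frac{t^2\Delta(\rho Z)}{\Gamma} = \frac{t^2}{\Gamma}\left(\rho\Delta Z + 2\frac{\rho'}{\rho}\partial_t\Gamma - 2\frac{(\rho')^2}{\rho}Z + \rho''Z\right) \le 13 + 6t|\bm{b}| \le 13 + 18N + \frac{t^2|\bm{b}|^2}{2N}.
\]
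Hence $\Delta P_\sigma(\bx) < 0$, a contradiction.

\noindent\textbf{Step 4:} We have shown that $P_\sigma \ge 0$ for every $\sigma > 0$. Letting $\sigma \to 0^+$, we get $|\nabla u| \le LZ \le L\partial_t u$. Thus $u$, extended by $m$ below the bed, is nondecreasing in every direction $(\xi,1)$ with $|\xi| \le 1/L$. This gives $\eta(x') \le \eta(x) + L|x' - x|$ and completes the proof.
\end{proof}

\begin{rmk}
\label{deep}
Theorem \ref{main} also holds on deep water, that is, for periodic $t$-pairs in $\{t > 0\}$ with $u = 0$ on $\{t = 0\}$ and $u > 0$ for $t$ large. Indeed, $u = ct - d$ up to an error that decays exponentially with its derivatives. The horizontal mean of $u$ is convex and is $O(t^{3/2})$ at zero, so $c, d > 0$. Choose $T$ such that $\partial_t w > 0$ and $w < c$ for $t \ge T$. By subharmonicity, $w \le \max w(\cdot,T) < c$ for $t \le T$. Hence, for $h$ large, $(\ref{bed})$ holds with some $\delta > 0$, which we take so small that $3\e h^{5/2} < 1/2$, and $LZ > \Gamma$ on $\{t = h\}$. The proofs above now apply, with $\U$ the family of horizontal translates of the pair.
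\end{rmk}

\section{Proofs of Corollary \ref{stokes} and Theorem \ref{nomin}}
\label{consequences}
\begin{proof}[Proof of Corollary \ref{stokes}]
Assume that $\eta(0) = 0$. Along a sequence $r \to 0^+$, the functions $r^{-3/2}u(r\,\cdot)$ and $r^{-1}\eta(r\,\cdot)$ converge to limits $u_0$ and $\eta_0$. Here $\eta_0$ is Lipschitz continuous and $(u_0,\chi_{\{t > \eta_0\}})$ is a $t$-pair in $\{t > 0\}$. Since $|\nabla u|^2 \le t$, a cut-off argument extends (\ref{inner}) to fields that do not vanish near $\{t = 0\}$. We can therefore use Theorem 3.5 and Lemmas 4.1 and 4.2 in \cite{VW}. These state that
\[
r^{-N-1}\int_{B_r}\left(|\nabla u|^2 + t\chi_{\{u > 0\}}\right)d\bx - \frac{3}{2}r^{-N-2}\int_{\partial B_r}u^2\,d\HH
\]
is nondecreasing in $r$, that $u_0$ is homogeneous of degree $3/2$, and that the limit of this quantity at zero is $\int_{B_1 \cap \{t > \eta_0\}}t\,d\bx$.

Suppose that $u_0 \equiv 0$. Then $\eta_0 \equiv 0$ by Lemma \ref{density} $(i)$. As the last integral does not depend on the sequence, $\eta(x) = o(|x|)$. Near the origin, $\{u > 0\}$ then contains every circular cone $\{t \ge \theta|x|\} \setminus \{\bm{0}\}$, $\theta > 0$. For $\theta$ small, the positive homogeneous harmonic function that vanishes on the boundary of this cone has degree less than $3/2$. A multiple of it lies below $u$ near the origin, contrary to (\ref{growth}). Hence $u_0 \not\equiv 0$, and $u_0$ is positive and harmonic in $\{t > \eta_0\}$.

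The same argument applies to iterated blow-up limits at stagnation points. If $\Sigma$ had dimension greater than $N - 2$, Federer's dimension reduction (see Appendix A in \cite{Si}) would produce one that is independent of $x$. It would be a positive multiple of $t^{3/2}$, which is not harmonic.

If $N = 2$, then $\{u_0 > 0\}$ is a sector of opening $2\pi/3$, in which $|\nabla u_0|^2 = c|\bx|$ with $c > 0$. Since $|\nabla u_0|^2 \le t$, neither side is horizontal, and by Theorem \ref{flat} $(ii)$ we have $c|\bx| = t$ on both. Thus the sector is symmetric and $\eta_0(x) = |x|/\sqrt{3}$ for every sequence. This gives the expansion of $f$, which shows that the points of the closed set $\Sigma$ are isolated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nomin}]
All integrals are taken over one period. Let $\Omega \coloneqq \{\eta < t < h\}$, and let $\psi \ge 0$ be smooth, periodic, and supported in $\{0 < t < h\}$. For small $s > 0$, the function $(u - s\psi)_+$ is an admissible competitor. Let $\omega_s \coloneqq \{0 < u \le s\psi\}$. Using the identity $\int_\Omega\nabla u \cdot \nabla\min\{u,s\psi\}\,d\bx = 0$, we find
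\[
\J_h((u - s\psi)_+) - \J_h(u) = s^2\int_{\Omega \setminus \omega_s}|\nabla\psi|^2\,d\bx - \int_{\omega_s}\left(t - |\nabla u|^2\right)d\bx.
\]
The layer $\omega_s$ has thickness $s\psi/\sqrt{t} + O(s^2)$, and $\partial_\nu(t - |\nabla u|^2) = a$ on $F$. Dividing by $s^2$ and letting $s \to 0^+$, we obtain
\[
\mathcal{Q}(\psi) \coloneqq \int_\Omega|\nabla\psi|^2\,d\bx - \int_F\frac{a}{2t}\psi^2\,d\HH \ge 0.
\]
By density, and since $\mathcal{Q}(|\psi|) = \mathcal{Q}(\psi)$, this holds for all periodic Lipschitz functions that vanish on the bed and near $\{t = 0\}$.

Let $U \coloneqq \partial_{x_i}u$. This function vanishes on the bed, and $\partial_\nu U = -aU/(2t)$ on $F$ by (\ref{robin}). Set $\zeta_r \coloneqq \min\{1,(t/r - 1)_+\}$. An integration by parts and the bound $U^2 \le t$ give
\[
\mathcal{Q}(\zeta_r|U|) = \int_\Omega U^2|\nabla\zeta_r|^2\,d\bx \le 2\mathcal{L}^{N-1}(\{\eta < 2r\}).
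\]
By Corollary \ref{stokes}, the right-hand side tends to zero with $r$. The Cauchy--Schwarz inequality for $\mathcal{Q}$ then yields $\int_\Omega\nabla|U| \cdot \nabla\psi\,d\bx = 0$ for every $\psi \in C^\infty_c(\Omega)$. Thus $|U|$ is harmonic in the connected set $\Omega$. By periodicity it vanishes somewhere in $\Omega$, so $U \equiv 0$.
\end{proof}

\section{Proof of Theorem \ref{existence}}
\label{proofexistence}
We follow the usual scheme of global bifurcation with a nodal condition (see, for example, \cite{CS}). The compactness that it requires comes from Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{existence}]
Let $\mu(\tau) \coloneqq \sqrt{\tau}\,(h - \tau)$. This function is strictly concave, has its maximum at $h/3$, and $\eta \equiv \tau$ is a solution exactly when $m = \mu(\tau)$.

\noindent\textbf{Step 1:} Fix $\alpha \in (0,1)$, and let $X \subset C^{2,\alpha}$ and $Y \subset C^{1,\alpha}$ consist of the functions on $\RR^{N-1}$ with the periodicity and the symmetries in the statement. Let $\mathcal{O}$ be the set of $(\tau,\xi) \in (0,h/3) \times X$ such that $\eta \coloneqq \tau + \xi$ takes values in $(0,h)$. Let $u$ be the periodic harmonic function in $\{\eta < t < h\}$ that equals $0$ on the graph of $\eta$ and $\mu(\tau)$ on the bed, and define
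\[
\mathcal{F}(\tau,\xi) \coloneqq |\nabla u(\cdot,\eta)|^2 - \eta.
\]
By flattening the domain and using Schauder theory, we see that $\mathcal{F} \colon \mathcal{O} \to Y$ is smooth. Its zeros are variational solutions by Proposition \ref{bernstein}, and hence are analytic. At a zero, $D_\xi\mathcal{F}$ is a compact perturbation of the isomorphism $\zeta \mapsto 2|\nabla u|\Lambda(\zeta\partial_t u)$, where $\Lambda$ is the Dirichlet-to-Neumann map with zero data on the bed. It is therefore Fredholm of index zero. At $(\tau,0)$ it is the Fourier multiplier
\[
2\tau|j|\coth(|j|(h - \tau)) - 1, \qquad j \in k\mathbb{Z}^{N-1},
\]
understood as a limit for $j = 0$. This is strictly increasing in $|j|$ and has positive derivative in $\tau$. Theorem \ref{bif} thus applies at $\tau_0$, with $\xi_0 \coloneqq -\sum_i\cos(kx_i)$. Let $\mathcal{C}$ be the resulting component.

\noindent\textbf{Step 2:} Consider a nonconstant periodic solution with $\eta > 0$. As in \cite{KNo}, we compare $u$ with the affine functions of $t$ that equal $m$ on the bed and vanish at $\min\eta$ and at $\max\eta$. Hopf's lemma gives $\mu(\min\eta) < m < \mu(\max\eta)$. Consequently,
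\begin{equation}
\label{conj}
m = \mu(\tau) \text{ for some } \tau \in (0,h/3), \quad \text{and} \quad \min\eta < \tau.
\end{equation}
Let $\mathcal{N} \subset X$ be the open set of functions $\eta$ such that $\partial_1\eta > 0$ for $0 < x_1 < \la/2$, $\partial_1^2\eta > 0$ for $x_1 = 0$, and $\partial_1^2\eta < 0$ for $x_1 = \la/2$. We claim that a nonconstant solution $\eta > 0$ in $\overline{\mathcal{N}}$ belongs to $\mathcal{N}$.

Let $\Omega' \coloneqq \{0 < x_1 < \la/2,\ \eta < t < h\}$, and let $F'$ be its free surface. The harmonic function $U \coloneqq -\partial_1 u$ vanishes on the sides of $\Omega'$ and on the bed. On $F'$ it equals $\partial_t u\,\partial_1\eta \ge 0$, which is not identically zero by the permutation symmetry. Thus $U > 0$ in $\Omega'$. Since $\partial_\nu U = -aU/(2t)$, Hopf's lemma gives $U > 0$ on $F'$.

Near $\{x_1 = 0\}$ write $x_1 = |\omega|$ with $\omega \in \RR^3$. As $U$ is odd and $\eta$ is even in $x_1$, the quotient $U/x_1$ is a positive harmonic function in a smooth domain of $\RR^{N+2}$. It is smooth up to the boundary, where it satisfies a Robin condition with the bounded coefficient $a/(2t) + \nu_1/x_1$. By Hopf's lemma it is positive there, that is, $\partial_1^2\eta > 0$ for $x_1 = 0$. The side $x_1 = \la/2$ is treated in the same way, and the claim follows.

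\noindent\textbf{Step 3:} Suppose that $(\tau_n,\xi_n)$ are zeros of $\mathcal{F}$ with $\eta_n \in \mathcal{N}$, that $\tau_n \to \tau \in (0,h/3]$, and that $\eta_n$ converges in $X$ to a constant in $(0,h)$. We claim that this constant is $\tau$ and that $\tau = \tau_0$. The first assertion holds because the constant is at most $\tau$ by (\ref{conj}), and $\mu$ takes the value $\mu(\tau)$ at it.

For the second, let $G \coloneqq \sin(kx_1)\sinh(k(h - t))$. Green's formula in $\Omega_n'$, over one period in the remaining variables, gives
\[
\int_{F_n'}U_nG\left(k\nu_1\cot(kx_1) - k\nu_t\coth(k(h - t)) + \frac{a_n}{2t}\right)d\HH = 0.
\]
Here $U_nG > 0$, $a_n \to 1$, and $|\nu_1\cot(kx_1)| \le C\|D^2\eta_n\|_\infty \to 0$. Hence the expression in parentheses converges uniformly to $1/(2\tau) - k\coth(k(h - \tau))$, which must be zero.

Translation by $\la/2$ in all horizontal variables exchanges $\mathcal{N}$ and $-\mathcal{N}$, so Steps 2 and 3 also apply to $-\mathcal{N}$. Since $\xi_0 \in \mathcal{N}$, it follows that $(\tau_0,0)$ together with the points of $\mathcal{C}$ where $\xi \in \mathcal{N} \cup (-\mathcal{N})$ forms an open and closed subset of $\mathcal{C}$, and hence all of it. By Theorem \ref{bif}, $\mathcal{C}$ is not compact.

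\noindent\textbf{Step 4:} Suppose that $\min\eta \ge d > 0$ on $\mathcal{C}$. Then $\tau \ge d$ by (\ref{conj}), so $m$ is bounded away from zero. By Lemma \ref{compact}, Proposition \ref{moving}, and Lemma \ref{regular}, every sequence in $\mathcal{C}$ has a subsequence that converges smoothly to a solution with $d \le \eta < h$ and $\tau \in [d,h/3]$. If $\tau = h/3$, the limit is constant by (\ref{conj}), which is excluded by Step 3. Thus $\mathcal{C}$ is compact, a contradiction. Since $\mathcal{C}$ is connected, $\min\eta$ takes every value in $(0,\tau_0)$ on it. This proves the theorem for $H < h$.

\noindent\textbf{Step 5:} We show that $m$ is bounded away from zero among solutions in $\mathcal{N}$. The function $R \coloneqq U/\partial_t u$ is positive in $\Omega' \cup F'$ and, by (\ref{robin}), satisfies
\[
\dive\big((\partial_t u)^2\nabla R\big) = 0 \quad \text{in } \Omega', \qquad (\partial_t u)^2\partial_\nu R = -\frac{\nu_t}{2}R \quad \text{on } F'.
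\]
Testing with $\zeta^2/R$, where $\zeta \in C^\infty_c(\{0 < x_1 < \la/2,\ t < h\})$, we obtain
\begin{equation}
\label{picone}
\frac{1}{2}\int\zeta(x,\eta(x))^2\,dx \le \int_{\Omega'}(\partial_t u)^2|\nabla\zeta|^2\,d\bx \le C(\zeta)\,m\sqrt{h}.
\end{equation}
The last inequality holds because $0 \le \partial_t u \le \sqrt{h}$ and $\int_0^h\partial_t u\,dt = m$. Fix a closed ball $B' \subset \{0 < x_1 < \la/2,\ |x| < h/(120N)\}$. By (\ref{conj}) and Theorem \ref{main} $(iii)$, $\eta(0) < h/3$ and $\eta \le 2h/3$ on $B'$. Choosing $\zeta = 1$ on $B' \times [0,2h/3]$ in (\ref{picone}), we get $m \ge c(N,h,\la) > 0$.

Finally, by Step 4 there are solutions $\eta_n \in \mathcal{N}$ with $\eta_n(0) \to 0$. A subsequence converges to a variational solution with $m > 0$, and the functions $\eta_n$ converge uniformly by Theorem \ref{main} $(iii)$. The limit has the required symmetries and satisfies $\eta(0) = 0$. By Corollary \ref{stokes} it is not constant. This settles the case $H = h$.
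\end{proof}

\end{document}
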